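\documentclass[10pt]{amsart}
\usepackage{amssymb}
\def\bR{\mathbf{R}}
\def\bT{\mathbf{T}}
\def\bE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\g{\gamma}
\def\si{\sigma}
\def\om{\omega}
\def\dd{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[The Boltzmann System for Aerosol Flows]{A Derivation of the Boltzmann System for Aerosol Flows from the Dynamics of Solid Particles in a Rarefied Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the multicomponent Boltzmann system of aerosol theory from the deterministic dynamics of solid particles and gas molecules, in the Boltzmann-Grad limit. Particles and molecules may be rotating rigid bodies of arbitrary smooth, strictly convex shapes, with a continuum of sizes and masses. The particles may also be spheres that exchange heat with the gas by diffuse reflection. For positive initial densities, the derivation holds on every time interval on which the Boltzmann system has a solution with a Gaussian upper bound. No smallness or smoothness is assumed. The proof uses no formula for the collision law. It relies on Liouville's theorem, energy conservation, Galilean invariance and the finite range of the interaction. Its main step is a concentration estimate for the conditional intensity of the gas, which prevents the sudden formation of a macroscopic collision cluster.
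\end{abstract}

\maketitle

\section{Introduction}

An aerosol is a gas carrying a large number of small solid particles or droplets. It can be described

(a) by Newton's laws for all particles and molecules,

(b) by a system of Boltzmann equations for the two phases, or

(c) by a fluid-kinetic model such as the Vlasov-Navier-Stokes system.

Bernard, Desvillettes, Golse and Ricci \cite{BDGR} passed formally from (b) to (c), for a class of collision kernels that includes elastic collisions and the diffuse reflection law of Charles \cite{Ch}. A rigorous version for hard spheres and small data is given by Li and Xiong \cite{LX}. The introduction of \cite{BDGR} leaves open whether (b) can itself be justified from the dynamics of solid particles in a rarefied gas. This question is the subject of the present paper.

Lanford \cite{La} derived the Boltzmann equation from identical hard spheres for a fraction of the mean free time. Short-time results are also known for radial potentials \cite{GST,PSS} and for binary mixtures of hard spheres \cite{AMP}. They are of little use for aerosols, since the limit from (b) to (c) involves an unbounded number of collisions per particle. Deng, Hani and Ma \cite{DHM1,DHM2} removed the restriction on time for identical hard spheres. Their theorem has been extended to tori of higher dimension \cite{Hua} and to short-range potentials \cite{DJW,OAI}.

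These results concern spherical particles without internal structure, and their proofs use the geometry of the scattering to estimate recollisions. Dust grains and most molecules are of a different kind. They rotate, they store energy, and two of them may strike each other many times in one encounter. Kinetic equations for such bodies go back to Curtiss \cite{Cu} and to Kagan and Afanas'ev \cite{KA}. To our knowledge they have not been derived from Newton's laws, even for short times.

Theorem \ref{T-main} below derives (b) from (a), on the whole interval where the kinetic solution has a Gaussian bound, for every dynamics satisfying four structural assumptions. It covers polydisperse clouds of non-spherical particles in a gas of non-spherical molecules. It also covers particles that reflect molecules diffusely and have a finite heat capacity.

The obstacle to iterating a short-time argument is that the few bodies on which one has no control could infect a positive fraction of the system in an arbitrarily short time. We exclude this as follows. At the start of a short time interval, we remove a small cluster from the system and run the dynamics backward. Typically only boundedly many initial data change. So the conditional intensity of the cluster, given all other bodies, is close to a local function of the initial data. Its integral over the clusters crossing a space-time cell of microscopic size $r$ has relative variance $O(r^2)$. It is then under control on nearly all cells at once, wherever the uncontrolled bodies may be, and these can only multiply at a bounded rate.

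The division of time into short layers is taken from \cite{DHM1}. Clusters of trajectories and their tree bounds are used as in \cite{BGSS}. The conditional intensity and its integral identity are classical \cite{NZ}, as is the Poincar\'e inequality for a dilute Gibbs process \cite{BCC}. The Gronwall argument for large clusters resembles uniqueness proofs for coagulation equations \cite{No}.

Section \ref{S-2} describes the microscopic models. Section \ref{S-3} states the assumptions, verifies them on the models and defines the limiting system. Section \ref{S-4} contains the theorem and its proof.

\section{Solid Particles in a Rarefied Gas}\label{S-2}

\subsection{Bodies and configurations}

Particles and molecules are both called \emph{bodies}. Their size is of order $r\ll1$, and we set $N=r^{-2}$. The state of a body is
$$
z=(x,v,\xi)\in Z:=\bT^3\times\bR^3\times\Xi\,,
$$
where $x$ is its center of mass and $v$ its velocity. The internal state $\xi$ includes the species and lies in a $\si$-finite standard Borel space $(\Xi,\dd\xi)$. The mass $m(\xi)$ is bounded above and away from zero. The internal energy $e(\xi)\ge0$ satisfies $\int e^{-\beta e(\xi)}\dd\xi<\infty$ for all $\beta>0$. An isolated body moves by
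$$
T^r_tz=(x+tv,\,v,\,\varphi_{t/r}\xi)\,,
$$
where $\varphi$ is a measurable flow preserving $\dd\xi$, $m$ and $e$.

A \emph{configuration} is a finite set $A\subset Z$. Its \emph{weight} is
$$
\|A\|=\sum_{z\in A}\|z\|\,,\qquad\|z\|=1+\tfrac12m(\xi)|v|^2+e(\xi)\,.
$$
Two bodies may \emph{overlap} only if their centers are at distance less than $r$. A configuration is \emph{admissible} if it has no overlapping pair. We use the notation
$$
\int F(A)\,\dd A=\sum_{p\ge0}\frac{N^p}{p!}\int_{Z^p}F(\{z_1,\dots,z_p\})\,\dd z_1\cdots\dd z_p\,,\qquad g^A=\prod_{z\in A}g(z)\,.
$$
The initial configuration $\om$ has the grand canonical law
\begin{equation}\label{init}
\mathcal Z^{-1}g_0^{\om}\,\one_{adm}(\om)\,\dd\om\,,
\end{equation}
and $X(t)$ denotes the configuration at time $t$.

\subsection{Two models}

\subsubsection{Rigid convex bodies}\label{SS-rigid}

The species $\alpha$ ranges over a space of finite measure. Each species has a mass $m_\alpha$ and an inertia tensor $I_\alpha$, both bounded above and below. It has a shape $\Omega_\alpha$, which is a smooth convex body with positive curvature, contained in the open ball of radius $\frac12$ about its center of mass. All these depend measurably on $\alpha$. We take $\xi=(\alpha,O,J)$ with $O\in SO(3)$ and $J\in\bR^3$, and $\dd\xi=\dd\alpha\,\dd O\,\dd J$.

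The body occupies $x+rO\Omega_\alpha$. In its own frame it has inertia tensor $r^2I_\alpha$ and angular momentum $rJ$. Thus $e=\frac12J\cdot I_\alpha^{-1}J$, and $\varphi$ is the flow of Euler's top. At contact, two bodies receive opposite impulses along their common normal, of the nonzero strength that conserves energy.

\subsubsection{Diffuse reflection}\label{SS-diff}

Here there are two species of spheres, of radii less than $r/2$. Molecules have no internal variable. A particle carries $(y,I)$, where $y\in\bR^3$, $y_3>0$ and $I>0$, with
$$
\dd\xi=y_3\,\dd y\,I^{\kappa-1}\dd I\,,\qquad e=\tfrac12\mu|y|^2+I\,.
$$
Here $\kappa>0$, and $\mu$ is the reduced mass of a particle and a molecule. The flow $\varphi$ is any flow as above that is ergodic on each energy shell.

Bodies of the same species collide elastically. For each unit vector $\nu$, choose measurably a rotation $R_\nu$ taking the third basis vector to $\nu$. When a molecule hits a particle with relative velocity $u$ at a point with outer normal $\nu$, the velocity of their center of mass is unchanged and
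\begin{equation}\label{swap}
(u,y)\mapsto(R_\nu y,\,-R_\nu^{-1}u)\,.
\end{equation}
If $(y,I)$ is equidistributed on the shell of energy $e$, the outgoing relative velocity $u'$ has density proportional to $(u'\cdot\nu)_+(e-\frac12\mu|u'|^2)_+^{\kappa-1}$. This is diffuse reflection on a particle of finite heat capacity. As $\kappa\to\infty$ with $e/\kappa$ fixed, it becomes the Maxwellian law used in \cite{Ch} and \cite[Section 2.3.3]{BDGR}.

\section{Assumptions on the Dynamics}\label{S-3}

\noindent\textbf{Assumption (H1).} The motion of almost every admissible configuration is defined for all $t\in\bR$. Bodies keep their identity, and their centers follow Lipschitz paths with $\dot x=v$. The flow preserves admissibility, the measure $\dd A$ and the weight $\|A\|$.

\smallskip
\noindent\textbf{Assumption (H2).} The flow and its domain are invariant under the Galilean transformations $(x,v,\xi)\mapsto(x+x_0+tu,v+u,\xi)$.

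\smallskip
\noindent\textbf{Assumption (H3).} A single body follows $T_t^r$. Two groups of bodies move independently as long as no center of the first is at distance less than $r$ from a center of the second.

\smallskip
\noindent\textbf{Assumption (H4).} While two bodies are within distance $r$, their motion is obtained from a fixed two-body dynamics in $\bR^3$, satisfying (H1)-(H3) with $r=1$, by multiplying lengths and times by $r$.

\subsection{Verification of (H1)-(H4) for the two models}

\begin{proposition}
The models of sections \ref{SS-rigid} and \ref{SS-diff} satisfy (H1)-(H4).
\end{proposition}

\begin{proof}
Assumptions (H2)-(H4) and the conservation of weight follow from the definitions. For $p$ rigid bodies of given species, the motion is the billiard in $(\bT^3\times SO(3))^p$ for the kinetic energy metric. Bodies $i$ and $j$ are in contact when $x_j-x_i\in r\,\partial(O_i\Omega_i-O_j\Omega_j)$. This is a smooth hypersurface, because support functions add and the curvatures are positive. Its conormal involves the positions $x_i,x_j$ and no others, so two such hypersurfaces are transversal. Hence grazing and simultaneous contacts occur on a null set.

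The map from one impact to the next preserves the flux measure, which is finite when the weight is bounded. By Poincar\'e recurrence, impacts do not accumulate on almost any orbit. The flow is therefore global and preserves Liouville's measure; see \cite[Chapter 6]{CFS}.

The same argument applies to the second model. Indeed \eqref{swap} conserves energy and maps the incoming flux $|u\cdot\nu|\,\dd u\,y_3\,\dd y$ bijectively onto the outgoing one.
\end{proof}

\subsection{The limiting Boltzmann system}

Take $r=1$ and two bodies with $x_*-x=\nu$, $|\nu|=1$. They are incoming if $(v-v_*)\cdot\nu>0$ and outgoing if $(v-v_*)\cdot\nu<0$. The flux measure is $|(v-v_*)\cdot\nu|\,\dd\nu\,\dd v\,\dd\xi\,\dd v_*\dd\xi_*$.

Modulo translations, the region $|x-x_*|\le1$ has finite measure when the weight is bounded, and each orbit enters it at most once. By (H1), almost every incoming pair therefore leaves this region, and the same holds backward in time. The map from incoming to outgoing data is thus a flux-preserving bijection, up to null sets. For outgoing data, we denote by primes the corresponding incoming states, and set
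$$
Q(g)=\int\big(g(x,v',\xi')g(x,v'_*,\xi'_*)-g(x,v,\xi)g(x,v_*,\xi_*)\big)\big((v_*-v)\cdot\nu\big)_+\dd\nu\,\dd v_*\dd\xi_*\,.
$$
Let $\langle h\rangle$ be the time average of $h\in L^1(Z)$ along $\varphi$, which exists in $L^1$ by the mean ergodic theorem. The Boltzmann system is
\begin{equation}\label{Bol}
\partial_tg+v\cdot\nabla_xg=\langle Q(g)\rangle\,,\qquad g=\langle g\rangle\,,\qquad g|_{t=0}=g_0\,.
\end{equation}
It is understood in the form $g(t)=T_tg_0+\int_0^tT_{t-s}\langle Q(g(s))\rangle\dd s$, where $T_t$ is free transport in $x$.

For two species of elastic spheres, \eqref{Bol} is the system of \cite[Section 2]{BDGR} with hard sphere kernels. For rigid bodies it is the kinetic equation averaged over the phases of free rotation, with all the impacts of an encounter taken into account.

\section{Passage to the Limit}\label{S-4}

\subsection{Statement of the main result}

\begin{theorem}\label{T-main}
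Assume (H1)-(H4). Let $T>0$ and let $g$ be a solution of \eqref{Bol} on $[0,T]$ such that, for some $C_0,\beta>0$,
$$
0\le g(t,z)\le G(z):=C_0e^{-\beta\|z\|}\,,\qquad\inf_{\|z\|\le K}g_0(z)>0\quad\hbox{for each }K\,.
$$
Let the initial configuration have the law \eqref{init}. Then, for each $t\in[0,T]$,
$$
\lim_{r\to0}\ \sup_{|\psi(z)|\le\|z\|}\bE\,\Big|\,r^2\sum_{z\in X(t)}\psi(z)-\int_Z\psi(z)g(t,z)\,\dd z\Big|=0\,.
$$
In particular, the rescaled one-body density converges to $g(t)$ in $L^1(Z,\|z\|\dd z)$.
\end{theorem}

\subsection{Proof of Theorem \ref{T-main}}

It suffices to treat $t=T$. We cut $[0,T]$ into intervals $I_k=[t_k,t_{k+1}]$, $0\le k<L$, of a length $\tau$ fixed in Step 2, and write $X_k=X(t_k)$. Constants never depend on $r$, and $o(\cdot)$ refers to $r\to0$. Subsets of $X(t)$ have absolutely continuous laws, so that null sets can be ignored.

We use four elementary facts. First, \eqref{init} gives
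\begin{equation}\label{GNZ}
\bE\sum_{A\subset\om}F(A,\om\setminus A)=\bE\int g_0^A\one_{adm}(A\cup\om)F(A,\om)\,\dd A\,.
\end{equation}
Second, since $\mathcal Z\ge1$ and $G^U$ is invariant under the flow,
\begin{equation}\label{Liou}
\hbox{the law of }X(t)\hbox{ is at most }G^U\dd U\,.
\end{equation}
Third, for small $r$,
\begin{equation}\label{Poinc}
\Var F(\om)\le2\,\bE\sum_{z\in\om}\big(F(\om)-F(\om\setminus z)\big)^2\,.
\end{equation}
To see this, consider the process in which bodies die at rate $1$ and are born with intensity $Ng_0$ when they overlap no other. It is reversible for \eqref{init}, and its Dirichlet form is the expectation in \eqref{Poinc}. Couple two copies. Each discrepancy dies at rate $1$ and creates another at rate at most $CNr^3\le\frac12$. So the semigroup applied to a bounded function has variance $O(e^{-t})$, and the spectral theorem gives \eqref{Poinc}.

Fourth, we say that two paths \emph{touch} when they are within distance $r$ at the same time. Let $\g,\g'$ be finite families of paths with velocities $v_i,v'_j$, and translate $\g'$ by a uniform point of $\bT^3$. The law of their first touching time after $t$ is at most
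\begin{equation}\label{tube}
\pi r^2\sum_{i,j}|v_i(\si)-v_j'(\si)|\,\dd\si+\tfrac43\pi r^3|\g||\g'|\,\delta_t\,.
\end{equation}
The same holds backward in time. We write $\g(A)$ for the paths of $A$ evolving in isolation.

\subsubsection{Step 1: Connected sets}

Fix an integer $n$. Consider a finite set $A$ of states, each dated by one of the times $jT/n!$. In one \emph{round}, we let every subset with a common date evolve in isolation on $[0,T]$ when this is possible, record its paths, and add its states at all the times $jT/n!$. The states and paths obtained in $n$ rounds are \emph{derived} from $A$. The set of these paths is $\Gamma_n(A)$. It increases with $n$ and $A$, and is Galilean covariant. The number and speeds of its paths are bounded in terms of $n$ and $\|A\|$.

Let $J$ be a time interval.
\begin{itemize}
\item $A$ and $B$ are \emph{linked} in $J$ if a path of $\Gamma_n(A)$ touches one of $\Gamma_n(B)$ during $J$.
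\item A set is \emph{connected} in $J$ if it is a singleton, or the disjoint union of two connected sets that are linked in $J$.
\item $U$ is \emph{attached} to $A$ in $J$ if $U=D_1\sqcup\dots\sqcup D_p$, where each $D_i$ is connected and linked to $A\cup D_1\cup\dots\cup D_{i-1}$ in $J$.
\item A \emph{pattern} at time $t$ is a set of states dated $t$ that is connected in $[t,T]$.
\end{itemize}
Such a set has \emph{order} $n$ if it is defined with $\Gamma_n$ and has weight at most $n$. \emph{Bounded order} means an order independent of $r$. By default $J=[0,T]$.

\begin{lemma}\label{L-conn}
(a) If $D$ is connected, and meets $E$ or is linked to $E$, then $D\setminus E$ is attached to $E$. If $E$ is also connected, so is $D\cup E$.

(b) If each state of a connected set is derived from a connected set, the union of the latter sets is connected. Bounded orders remain bounded.

(c) The connected sets of order $n$ have measure at most $C_nN$. The sets of order $n$ attached to a given set of weight at most $n$ have measure at most $C_n$.
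\end{lemma}

\begin{proof}
In (a), the case where $D$ is disjoint from $E$ is the definition. Otherwise, if $D$ is not a singleton, split it as $D'\sqcup D''$ with $D'$ meeting $E$. Apply induction to $D'$ and $E$, then to $D''$ and $E\cup D'$. Assertion (b) follows from (a) by induction. For (c), by \eqref{tube}, a fraction at most $C_nr^2$ of the translates of a block is linked to a given set. Since $Nr^2=1$, induction gives both bounds.
\end{proof}

A \emph{cell} is the product of a time interval and a cube, with sides between $r$ and $2r$. A set $B$ \emph{visits} a cell if a path of $\Gamma_n(B)$ comes within distance $r$ of the cube during the time interval.

\begin{lemma}\label{L-boost}
(a) The connected sets of order $n$ that visit a cell $q$ have measure at most $C_nr$. If $q$ lies after time $s+\delta$, those that are also linked in $[0,s]$ to a given set of weight at most $n$ have measure at most $C_{n,\delta}r^3$.

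(b) The pairs of connected sets of order $n$ that are linked both in $[0,s]$ and in $[s,T]$ have measure $o(N)$.
\end{lemma}

\begin{proof}
The first bound is $C_nNr^3$, by translation invariance. Let $s_q$ be a time of $q$. For $|u|\le1$, apply to $B$ the Galilean transformation that adds $u(\si-s_q)$ to all positions at time $\si$. It preserves the measure and connectedness. It changes the weight by a bounded factor, and the distance to $q$ by $O(r)$. For fixed $B$, a link at a time $\si\le s$ forces $u$ to lie within $r/\delta$ of boundedly many curves of bounded length. These $u$ have measure at most $C_{n,\delta}r^2$. Averaging over $u$ proves (a).

In (b), the pairs linked in $[s,s+\delta]$ have measure at most $C_n(\delta+r)N$. For the others, the second set visits one of $O(1/r)$ cells along the paths of the first, after time $s+\delta-2r$. By (a) their measure is at most $C_{n,\delta}Nr^2$. Let $r\to0$, then $\delta\to0$.
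\end{proof}

\subsubsection{Step 2: Clusters and chains}

In a system evolving on $[t,s]$, join two bodies if they touch. The components are the \emph{clusters} on $[t,s]$. By (H3), each of them evolves as if it were isolated. A set of states is a \emph{virtual cluster} on $[t,s]$ if its isolated evolution has a single cluster. Following the successive mergers shows that it is connected in $[t,s]$.

\begin{lemma}\label{L-clus}
Let $b,c>0$. For states dated by either endpoint of an interval of length $h$,
$$
\int_{|E|=p}\one\{\{z\}\cup E\hbox{ is a virtual cluster}\}\,c^pe^{-2b\|E\|}\dd E\le\big(C_{b,c}(h+r)\big)^pe^{b\|z\|}\,.
$$
\end{lemma}

\begin{proof}
Fix the velocities and internal states, with weights $w_0,\dots,w_p$. Record a spanning forest of the initial touches, and then the mergers in their order. Each initial touch costs $Cr^3$. By \eqref{tube} and the conservation of weight, a merger of $D'$ and $D''$ costs $Cr^2\sum_{i\in D',j\in D''}w_iw_j\,\dd\si$. Expand these sums and integrate over the ordered times. By Cayley's formula, the positions have measure at most
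$$
\big(Cr^2(h+r)\big)^p\sum_{\rm trees}\ \prod_{\{i,j\}}w_iw_j=\big(Cr^2(h+r)\big)^pw_0\cdots w_p\Big(\sum w_i\Big)^{p-1}.
$$
Conclude with $x^p\le p!\,b^{-p}e^{bx}$.
\end{proof}

From now on $b=\beta/10$. If $\tau$ and $r$ are small, then on any subinterval of $I_k$, with $D=\{z\}\cup E$,
\begin{equation}\label{clus}
\int\one\{D\hbox{ is a virtual cluster}\}\,G^De^{4b\|D\|}\dd E\le Ce^{-5b\|z\|}\,.
\end{equation}

Let $\g$ be a finite family of paths and $s\in I_k$. A \emph{chain} for $(\g,s)$ is a sequence $D_1,\dots,D_p$ of sets of states dated $t_k$, with the following properties. The paths $\g(D_i)$ first touch $\g\cup\g(D_1)\cup\dots\cup\g(D_{i-1})$ at a time $\si_i$. The set $D_i$ is a virtual cluster on $[t_k,\si_i]$. Finally $s\ge\si_1>\dots>\si_p>t_k$. The weight of the chain is $\sum\|D_i\|$.

Choose $C_*$ with $1+|v|\le C_*\|z\|$, and let $\ell$ be such that $\sum_{\g}(1+|v|)\le C_*\ell$ at all times. Integrating the translations of $D_p,\dots,D_1$ by \eqref{tube} produces the factor
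$$
\frac{(C\tau r^2)^p}{p!}\Big(\ell+\sum\|D_i\|\Big)^p\prod\|D_i\|\le(C\tau r^2/b)^pe^{b\ell}\prod\|D_i\|e^{b\|D_i\|}\,.
$$
By \eqref{clus}, we can therefore fix $\tau$, independently of $r$, so that
\begin{equation}\label{chain}
\sum_{p\ge0}\int_{\rm chains}\prod_{i=1}^pG^{D_i}e^{b\|D_i\|}\dd D_i\le2e^{b\ell}\,.
\end{equation}

\subsubsection{Step 3: The induction hypotheses}

Given a body and a time $t_k$, let $A_k$ consist of this body. For $j<k$, let $A_j$ be the union of the clusters of $X$ on $I_j$ that contain a body of $A_{j+1}$. We call $A_0\subset\om$ the \emph{past} of the body. The body is \emph{$K$-good} at $t_k$ if $\|A_0\|\le K$, and $X_k^K\subset X_k$ is the set of these bodies. If a body is $K$-good at $t_{k+1}$, so is its whole cluster on $I_k$. This cluster has weight at most $K$ and lies in $X_k^K$.

A quantity $\mathcal E$ is \emph{negligible} if $\lim_{K\to\infty}\limsup_{r\to0}|\mathcal E|/N=0$. We prove by induction on $k$:

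\smallskip
\noindent$(\mathrm T_k)$\quad $\bE\|X_k\setminus X_k^K\|$ is negligible.

\smallskip
\noindent$(\mathrm S_k)$\quad For each $n$, the difference $\bE\sum_{A\subset X_k^K}a(A)-\int a(A)g(t_k)^A\dd A$ is negligible, uniformly over measurable $a$ with $|a|\le1$ supported on patterns of order $n$.

\smallskip
Since $X^K_k$ increases with $K$, $(\mathrm S_k)$ implies that for all fixed $n,K$, and such $a\ge0$,
\begin{equation}\label{upper}
\bE\sum_{A\subset X_k^K}a(A)\le\int a(A)G^A\dd A+o(N)\,.
\end{equation}

By \eqref{GNZ}, the correlation function of $\om$ at an admissible $A$ is $g_0^A(1-O(r|A|))$. In a non-admissible pattern, the smallest block containing an overlapping pair splits into two blocks to which Lemma \ref{L-boost}(b) applies with $s=0$. The rest of the pattern is attached to them. So these patterns have measure $o(N)$, and $(\mathrm T_0)$, $(\mathrm S_0)$ hold.

\begin{proposition}\label{P-bad}
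(a) Let $S$ be any random subset of $\om$. The expected number of connected subsets of $\om$ of order $n$ that meet $S$ is at most $C_n(N\bE|S|)^{1/2}$. Under $(\mathrm S_j)$, the same bound holds up to $o(N)$ for patterns in $X_j^K$ and $S\subset X_j$, with $C_n$ independent of $K$.

(b) Assume $(\mathrm S_j)$ and $(\mathrm T_{j+1})$. Call a body \emph{bad} if it is not $K$-good at $t_{j+1}$. The expected number of patterns $B\subset X_j^K$ of order $n$ such that a bad body touches $\Gamma_n(B)$ on $I_j$ is negligible.
\end{proposition}

\begin{proof}
Let $d_z$ be the number of sets in question that contain $z$. The union of two intersecting connected sets is connected. Hence $\bE\sum_zd_z^2\le C_nN$, by Lemma \ref{L-conn} and \eqref{GNZ} or \eqref{upper}. The Cauchy-Schwarz inequality gives (a).

For (b), fix $\delta>0$ and let $p=\lceil\delta N\rceil$. Consider the following event: there exist $S\subset X_j$ with $\|S\|\le\theta N$, and $p$ disjoint patterns $B$ of order $n$ in $X_j\setminus S$, each with $\Gamma_n(B)$ touching $\g(S)$ on $I_j$. For given $S$, such patterns have measure at most $C_n\|S\|$, by \eqref{tube}. By \eqref{Liou}, the event has probability at most
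$$
e^{2N\int G}\,(C_n\theta N)^p/p!\,.
$$
This tends to $0$ if $\theta\le\delta$ is small enough.

Now let $S$ be the set of bad bodies. It is a union of clusters, so it follows $\g(S)$. By $(\mathrm T_{j+1})$, we have $\|S\|\le\theta N$ with probability close to $1$ when $K$ is large. Add to $S$ a maximal disjoint family of touched patterns in $X_j^K\setminus S$. The resulting set meets every touched pattern. It has at most $(n+1)\delta N$ elements outside an event of small probability. On that event, use $\bE|X_j|^2\le CN^2$. Then apply (a) and let $\delta\to0$.
\end{proof}

\subsubsection{Step 4: Undisturbed paths}

Let $s\in I_j$ and let $U$ be a set of states dated $t_j$. Set $V_s(\g;U)=1$ if $\g(U)$ does not touch $\g$ on $[t_j,s]$, and $V_s(\g;U)=0$ otherwise. For a pattern $B\subset X_j^K$, let
$$
V^{n',K}_s(\g;B)=\sum(-1)^p\,.
$$
The sum runs over the chains $D_1,\dots,D_p$ for $(\g,s)$, $p\ge0$, of weight at most $n'$, made of disjoint subsets of $X_j^K\setminus B$.

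\begin{proposition}\label{P-void}
Assume $(\mathrm S_j)$ and $(\mathrm T_{j+1})$. Then
$$
\bE\sum_{B,\g}\big|V_s(\g;X_j\setminus B)-V_s^{n',K}(\g;B)\big|\le C_ne^{-bn'}N+\hbox{a negligible term}\,.
$$
The sum is over the patterns $B\subset X_j^K$ of order $n$ and the families $\g(B)\subset\g\subset\Gamma_n(B)$.
\end{proposition}

\begin{proof}
Decompose according to the cluster of $U$ that touches $\g$ first:
$$
V_s(\g;U)=1-\one\{U\hbox{ touches }\g\hbox{ at time }t_j\}-\sum_{D\subset U}V_{\si(D)}\big(\g\cup\g(D);U\setminus D\big)\,.
$$
The sum runs over chains with one element. Ties after $t_j$ have probability zero by \eqref{tube}. Iterate this identity as long as the chain has weight at most $n'$ and consists of subsets of $X_j^K$ of weight at most $K$. For $K\ge n'$ this produces $V_s^{n',K}$ and three kinds of errors.

First, the weight of the chain may exceed $n'$ for the first time, with its last element in $X^K_j$ and of weight at most $K$. By \eqref{upper} and \eqref{chain}, these terms contribute at most $C_ne^{-bn'}N+o(N)$.

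Second, the last element $D$ may have weight greater than $K$ or contain a body outside $X_j^K$. The term is nonzero only if $V_{\si(D)}=1$, and this happens for at most one $D$. Since $\g\supset\g(B)$, the sets $B,D_1,\dots,D$ and the remaining bodies then evolve independently in $X$ until $\si(D)$. So $D$ is part of an actual cluster and consists of bad bodies, one of which touches a path derived from $B$ and the earlier $D_i$. These sets form a pattern whose order is bounded in terms of $n,n'$. Proposition \ref{P-bad}(b) applies.

Third, a body may touch one of the paths at time $t_j$. If it is bad, Proposition \ref{P-bad}(b) applies again. Otherwise \eqref{upper} and \eqref{tube} bound the contribution by $o(N)$.
\end{proof}

A \emph{figure} $\Delta$ of order $n$ up to $t_k$ consists of the following data. For $j\le k$, a pattern $B_j$ of order $n$ at time $t_j$ is given. For $j<k$, the set $B_{j+1}$ is a subset of the isolated evolution of $B_j$ at time $t_{j+1}$, and a family $\g(B_j)\subset\g_j\subset\Gamma_n(B_j)$ is given. Each $B_0$ carries boundedly many figures. The figure is \emph{realized} in $\om\supset B_0$ if, for each $j<k$, no body of $X$ other than those of $B_j$ touches $\g_j$ on $I_j$. Let $\chi(\Delta;\om\setminus B_0)$ be the indicator of this event. It is set to zero if $\om$ is not admissible.

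A figure is a \emph{history} if $B_k$ is a single state, called its endpoint, $\g_j=\g(B_j)$, and each cluster of $B_j$ on $I_j$ contains a body of $B_{j+1}$. By Lemma \ref{L-conn}(b), $B_0$ is then connected in $[0,t_k]$. The elements of $X_k^K$ are in bijection with the realized histories such that $\|B_0\|\le K$.

A function $F(A;U)$, with $U$ a configuration dated $0$, is \emph{local} in $J$ if
$$
F(A;U)=F(A;U\setminus z)
$$
unless $z$ belongs to a subset of $U$ of bounded order attached to $A$ in $J$.

\begin{proposition}\label{P-loc}
Assume $(\mathrm S_j)$ and $(\mathrm T_{j+1})$ for all $j<k$. For each $n$ and $\theta>0$ there is a function $\tilde\chi(\Delta;U)\in\{0,1\}$, local in $[0,t_k]$ with $A=B_0$, such that for small $r$
$$
\bE\sum_{\Delta:\,B_0\subset\om}|\chi-\tilde\chi|(\Delta;\om\setminus B_0)\le\theta N\,.
$$
The sum is over the figures of order $n$ up to $t_k$.
\end{proposition}

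\begin{proof}
For $k=0$ take $\tilde\chi=1$. For $k=j+1$, write $\chi=\chi'\,V_{t_k}(\g_j;X_j\setminus B_j)$, where $\chi'$ refers to the figure up to $t_j$. If $\chi'=1$, then $B_j\subset X_j^n$. By Propositions \ref{P-void} and \ref{P-bad}(a), we can fix $n'$ and then $K$ so that replacing the last factor by $\one\{V^{n',K}_{t_k}\ge1\}$ changes at most $\theta N/3$ terms on average.

Now apply the induction hypothesis, with an error $\theta'$, to $\chi'$ and to the histories up to $t_j$ with weight at most $K$. In the definition of $V^{n',K}_{t_k}$, replace $X^K_j$ by the set of endpoints of the histories in $\om$ whose approximate indicator equals $1$. This defines $\tilde\chi$.

The histories of the states in a chain form, after removal of $B_0$, a set of bounded order attached to $B_0$ in $[0,t_k]$, by Lemma \ref{L-conn}. Hence $\tilde\chi$ is local. Moreover, the last replacement affects $\Delta$ only if $B_0$ lies in a connected set of bounded order that contains a figure with a wrong indicator. By Proposition \ref{P-bad}(a), this concerns at most $C_{n,n',K}\sqrt{\theta'}\,N$ figures on average. Choose $\theta'$ small.
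\end{proof}

\subsubsection{Step 5: The conditional intensity of a cluster}

In Steps 5 and 6 we assume $(\mathrm S_j)$ and $(\mathrm T_j)$ for all $j\le k$. The letter $\cC$ denotes a virtual cluster on $I_k$, dated $t_k$, with $\|\cC\|\le M$.

\begin{proposition}\label{P-W}
For all $M,K,\theta>0$ there is a function $W(\cC;\om)\ge0$, bounded uniformly in $r$ and local in $[0,t_k]$, such that $\bE W(\cC;\om)\le G^\cC$ and, for small $r$,
$$
\bE\sum_{\cC\subset X_k^K}F(\cC,X_k\setminus\cC)\le\bE\int W(\cC;\om)F(\cC,X_k)\,\dd\cC+\theta N
$$
for every measurable $F$ with values in $[0,1]$.
\end{proposition}

\begin{proof}
For $k=0$, take $W=G^\cC$ and use \eqref{GNZ}. Let $k\ge1$.

\smallskip
\noindent\emph{Diagrams.} For $\cC\subset X_k$, let $X'$ be the evolution with $X'(t_k)=X_k\setminus\cC$. We call $X$ \emph{old} and $X'$ \emph{new}. Starting from $B_k=\cC$ and $B'_k=\emptyset$, we define sets $B_j,B_j'$ such that $X_j\setminus B_j=X'(t_j)\setminus B_j'$.

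Identify the common states at time $t_{j+1}$. Join two bodies if they touch on $I_j$ in the old evolution or in the new one. Let $E_{j+1}$ be the set of common states that lie in the component of an element of $B_{j+1}\cup B'_{j+1}$. On $I_j$, the set $B_{j+1}\cup E_{j+1}$ evolves in isolation in $X$, and $B'_{j+1}\cup E_{j+1}$ evolves in isolation in $X'$. Let $B_j$ and $B'_j$ be their states at time $t_j$. All other bodies have the same paths on $I_j$ in both evolutions.

We call $\Delta=(\cC,E_k,\dots,E_1)$ the diagram of $\cC$. More generally, a \emph{diagram} is any such list for which the isolated backward evolutions are defined and join each element of $E_{j+1}$ to $B_{j+1}\cup B'_{j+1}$ as above. By (H1),
\begin{equation}\label{vol}
\dd\cC\,\dd E_k\cdots\dd E_1=\dd B_0=\dd\cC\,\dd B_0'\,,
\end{equation}
where the last two measures include a sum over the choices of the bodies that form the $E_j$.

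If $\|B_0\|$ is bounded, then each $B_j$ is a pattern, and $B'_0$ is attached to $\cC$ in $[0,t_k]$, with bounded orders. To see this, let $E^*\subsetneq E_{j+1}$. Run backward, each in isolation, the three groups $B_{j+1}\cup E^*$, $B'_{j+1}\cup E^*$ and $E_{j+1}\setminus E^*$. They reproduce the diagram until the third group first touches one of the other two, which must happen on $I_j$. At that time the touching body of the third group is on both its old and its new path.

Thus $E_{j+1}$ is exhausted by adding, one at a time, bodies whose old and new paths touch a path derived from $B_{j+1}$, $B'_{j+1}$ and the bodies already added. The old path is derived from the old cluster of the body on $I_j$. The new path is derived from its past in the new evolution, which is a subset of $B'_0$ connected in $[0,t_k]$. These pasts cover $B_0'$. Both claims follow from Lemma \ref{L-conn} by downward induction on $j$.

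A diagram therefore defines a figure, in which $\g_j$ consists of the old and the new paths. It is the diagram of $\cC$ in $\om\supset B_0$ exactly when this figure is realized.

\smallskip
\noindent\emph{Most diagrams are bounded.} We claim that, for $n$ large and $r$ small, the expected number of $\cC\subset X_k^K$ with $\|B_0\|>n$ is at most $\theta N/4$.

Suppose that, after discarding an arbitrarily small multiple of $N$ clusters, $B_{j+1}$ is known to be a pattern of bounded order in $X_{j+1}^{K_1}$. This holds for $j+1=k$. Let $B^0$ be the union of the clusters of $X$ on $I_j$ that meet $B_{j+1}$. It is a pattern of bounded order in $X_j^{K_1}$, and it determines $\cC$, $B_{j+1}$ and $B'_{j+1}$ up to boundedly many choices.

Given $B^i$, run $(B^i(t_{j+1})\setminus B_{j+1})\cup B'_{j+1}$ backward in isolation. If these paths touch no body of $X$ outside $B^i$ on $I_j$, then $B_j=B^i$. Otherwise let $\si_{i+1}$ be the latest touching time, let $D_{i+1}$ be the cluster on $I_j$ of the body touched, and set $B^{i+1}=B^i\cup D_{i+1}$. By (H3), the times $\si_i$ are nonincreasing. The total weight of the new paths is at most a constant plus $\sum_{l\le i}\|D_l\|$.

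The computation leading to \eqref{chain} therefore applies to the sequences $(D_i)$, with time reversed. When their weight is bounded, the Dirac masses in \eqref{tube} add only $O(r)$. Stop when $\sum\|D_i\|$ exceeds $n'$, or when $D_i$ consists of bodies that are not $K_2$-good at $t_{j+1}$. By \eqref{upper}, the first event, without the second, concerns at most $Ce^{-bn'}N+o(N)$ clusters $\cC$, with $C$ independent of $K_2$. The second is negligible as $K_2\to\infty$, by Proposition \ref{P-bad}(b). In the remaining cases $B_j$ is a pattern of bounded order in $X_j^{K_2}$. Downward induction proves the claim.

\smallskip
\noindent\emph{Construction of $W$.} From now on, diagrams satisfy $\|B_0\|\le n$. Set
$$
\lambda(\cC;\om)=\sum_{\Delta:\,B_k=\cC,\ B_0'\subset\om}\frac{g_0^{B_0}}{g_0^{B'_0}}\,\chi(\Delta;\om\setminus B_0')\,.
$$
At most one term is nonzero, because $\om$ and $\cC$ determine both evolutions. Since $\|B_0'\|\le\|B_0\|\le n$, the lower bound on $g_0$ gives $\lambda\le\Lambda$, with $\Lambda$ independent of $r$. Apply \eqref{GNZ} to $B_0$, then \eqref{vol}, then \eqref{GNZ} in the opposite direction to $B'_0$. This gives
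\begin{equation}\label{Pap}
\bE\sum_{\cC\subset X_k}\one\{\|B_0\|\le n\}F(\cC,X_k\setminus\cC)=\bE\int\lambda(\cC;\om)F(\cC,X_k)\,\dd\cC\,.
\end{equation}
The clusters counted on the left lie in $X_k^n$. So \eqref{upper} yields $\int(\bE\lambda-G^\cC)_+\dd\cC=o(N)$.

Take $\tilde\chi$ from Proposition \ref{P-loc}, with error $\theta/4$. Set it to zero when a body of $U$ is within distance $r$ of $B_0$; this is a local condition, under which $\chi=0$. Define $\tilde\lambda$ as $\lambda$, with $\tilde\chi$ in place of $\chi$. The same changes of variables give
$$
\bE\int|\lambda-\tilde\lambda|\,\dd\cC\le\bE\sum_{\Delta:\,B_0\subset\om}|\chi-\tilde\chi|\le\theta N/4\,.
$$
The function $\tilde\lambda$ is local in $[0,t_k]$, because $B'_0$ is attached to $\cC$ in this interval and $B_0$ is derived from $\cC\cup B_0'$. Let
$$
W_0=\min(\tilde\lambda,\Lambda)\,,\qquad W=W_0\min(1,G^\cC/\bE W_0)\,.
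$$
Then $\bE\int|W-\lambda|\,\dd\cC\le\theta N/2+o(N)$. With the claim and \eqref{Pap}, this completes the proof.
\end{proof}

\subsubsection{Step 6: Absence of large clusters}

\begin{proposition}\label{P-T}
Property $(\mathrm T_{k+1})$ holds.
\end{proposition}

\begin{proof}
The \emph{gel} at time $s\in I_k$ is the union of the clusters on $[t_k,s]$ of weight greater than $M$. Let $Ny(s)$ be its expected weight, and $N\delta_K=\bE\|X_k\setminus X_k^K\|$.

Perform the mergers one at a time, including those at time $t_k$. A body enters the gel in one of three ways. It may have weight greater than $M$ initially. It may take part in a merger of two light clusters, giving a virtual cluster of weight in $(M,2M]$. Or it may belong to a light cluster $\cC$ that touches the gel.

The entries involving a body outside $X_k^K$ have expected weight at most $4M\delta_KN$. The other entries of the first two kinds have expected weight at most $Ce^{-bM}N+o(N)$, by \eqref{upper} and \eqref{clus}. In the third case, the other bodies evolve as if $\cC$ were absent until the touch. So $\g(\cC)$ touches the gel of the system issued from $X_k\setminus\cC$. Proposition \ref{P-W} then gives
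\begin{equation}\label{gel}
y(s)\le\epsilon+\frac1N\,\bE\int\|\cC\|\,W(\cC;\om)\,\one\{\g(\cC)\hbox{ touches the gel of }X\hbox{ by time }s\}\,\dd\cC\,,
\end{equation}
where $\epsilon=Ce^{-bM}+4M\delta_K+M\theta+o(1)$.

Partition $I_k\times\bT^3$ into $O(r^{-4})$ cells, with time steps $s_0<s_1<\cdots$. Let $\one_q(\cC)$ indicate that $\g(\cC)$ comes within distance $r$ of the cell $q$, and set
$$
\Phi_q(\om)=\int\|\cC\|\,W(\cC;\om)\one_q(\cC)\,\dd\cC\,.
$$
A fraction at most $Cr^3\|\cC\|$ of the translates of $\cC$ has $\one_q(\cC)=1$. By \eqref{clus} and $\bE W\le G^\cC$,
\begin{equation}\label{mean}
\bE\Phi_q\le C_1r\,,\qquad\hbox{with }C_1\hbox{ independent of }M,K,\theta\,.
\end{equation}
Since $W$ is bounded, we also have $\Phi_q\le C_2r$, where $C_2\ge1$ may depend on $M,K,\theta$. Let $\delta=1/C_2$. We claim that
\begin{equation}\label{var}
\Var\Phi_q\le C'r^4\qquad\hbox{if }q\hbox{ lies after }t_k+\delta\,,
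\end{equation}
with $C'$ independent of $r$ and $q$.

By \eqref{Poinc} and locality, the variance is at most a constant times
$$
\iint\one_q(\cC_1)\one_q(\cC_2)\ \bE\,\#\{(U_1,U_2):U_1\cap U_2\ne\emptyset\}\,\dd\cC_1\dd\cC_2\,.
$$
Here $U_i\subset\om$ has bounded order and is attached to $\cC_i$ in $[0,t_k]$. Write $U_2=D_1\sqcup\dots\sqcup D_p$ as in the definition, and let $D_i$ be the first block that meets $U_1$. Then
$$
A=\cC_1\cup U_1\cup D_i\,,\qquad B=\cC_2\cup D_1\cup\dots\cup D_{i-1}
$$
are disjoint connected sets. Both visit $q$, and they are linked in $[0,t_k]$. The rest of $U_2$ is attached to $A\cup B$. By \eqref{GNZ} and Lemmas \ref{L-conn}(c) and \ref{L-boost}(a), the integral is $O(r\cdot r^3)$. This proves \eqref{var}.

From \eqref{mean} and \eqref{var}, summing over the cells after $t_k+\delta$,
$$
\bE\sum_q\big(\Phi_q-(C_1+1)r\big)_+\le\sum_q\frac{\Var\Phi_q}r=O(r^{-1})=o(N)\,.
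$$
This bound holds whichever cells the gel occupies. During $[s_{i-1},s_i]$, the number of cells it occupies is at most a fixed constant times its weight at time $s_i$. So \eqref{gel} gives
$$
y(s_l)\le\epsilon+o(1)+Cr\sum_{1\le i\le l}c_i\,y(s_i)\qquad(l\ge1)\,,
$$
where $c_i=C_2$ if $s_{i-1}<t_k+\delta$, and $c_i=C_1+1$ otherwise. For small $r$, we have $r\sum c_i\le2+(C_1+1)\tau$. The discrete Gronwall lemma yields $y(t_{k+1})\le C\epsilon+o(1)$, with $C$ independent of $M,K,\theta$.

A body whose cluster on $I_k$ has weight at most $M$ and lies in $X_k^K$ is $MK$-good at $t_{k+1}$. The other bodies have expected weight at most $(y(t_{k+1})+M\delta_K)N$. Choose $M$ large, then $K$ large and $\theta$ small.
\end{proof}

\subsubsection{Step 7: Factorization}

Proposition \ref{P-void} is now available on $I_k$. Let $s\in I_k$ be a rational multiple of $T$. For $B$ dated $t_k$, define
$$
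\cV(B)=\sum_{p\ge0}(-1)^p\int_{\hbox{\scriptsize chains for }(\g(B),s)}\ \prod_{i=1}^pg(t_k)^{D_i}\dd D_i\,.
$$
For $P$ dated $s$, define
$$
\rho^M(P)=\int g(t_k)^B\,\cV(B)\,\dd E\,.
$$
Here $B$ is the state at time $t_k$ of the isolated evolution of $P\cup E$. The integral is over the $E$ such that each cluster of this evolution on $[t_k,s]$ meets $P$ and has weight at most $M$. Let $f(s,z)=\rho^\infty(\{z\})$; this function depends on $r$. By \eqref{clus} and \eqref{chain},
\begin{equation}\label{fbound}
|f(s,z)|\le G_1(z):=Ce^{-5b\|z\|}\,,\qquad|f(s,z)-\rho^M(\{z\})|\le e^{-bM}G_1(z)\,.
\end{equation}
Let $Y^K(s)$ be the set of states at time $s$ of the bodies that are $K$-good at $t_{k+1}$.

\begin{proposition}\label{P-fact}
The difference $\bE\sum_{P\subset Y^K(s)}a(P)-\int a(P)f(s)^P\dd P$ is negligible, uniformly over $|a|\le1$ supported on patterns of order $n$ at time $s$.
\end{proposition}

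\begin{proof}
We may assume $a\ge0$. Let $\Sigma_{M,K}$ be the expected sum of $a(P)$ over the $P\subset X(s)$ whose clusters on $[t_k,s]$ have weight at most $M$ and lie in $X_k^K$. The union $B$ of these clusters is a pattern of bounded order at time $t_k$. A set $B$ is a union of actual clusters exactly when $V_s(\g(B);X_k\setminus B)=1$. Apply Proposition \ref{P-void} and $(\mathrm S_k)$, let $n'\to\infty$ using \eqref{chain}, and change variables by (H1). For fixed $M$, this shows that $\Sigma_{M,K}-\int a\rho^M\dd P$ is negligible.

Next we prove that
\begin{equation}\label{fact}
\int_{\hbox{\scriptsize patterns of order }n}\Big|\rho^M(P)-\prod_{z\in P}\rho^M(\{z\})\Big|\,\dd P=o(N)\,.
\end{equation}
By \eqref{chain}, we may restrict both sides to chains of bounded total weight. A term of the product consists of one connected group for each $z\in P$, made of a cluster containing $z$ and a chain. A term of $\rho^M(P)$ has the same structure unless one cluster contains two points of $P$: assign each $D_i$ to the group that it touches at time $\si_i$. The terms in which no two groups are linked in $[t_k,s]$ are the same on both sides. Indeed, the joint chain is then obtained by ordering the elements of the separate chains in time.

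Each remaining term contains two disjoint connected sets $R\ni z$ and $R'\ni z'$, linked in $[t_k,s]$, each containing exactly one point of $P$. If a cluster contains two points of $P$, take for $R,R'$ the first two subclusters meeting $P$ that merge in the backward evolution. The smallest block of the pattern $P$ containing $z$ and $z'$ splits into $P_1\ni z$ and $P_2\ni z'$, linked in $[s,T]$. Lemma \ref{L-boost}(b) applies to $P_1\cup R$ and $P_2\cup R'$, and all other states are attached to these. This proves \eqref{fact}.

By \eqref{fbound}, it follows that $\Sigma_{M,K}-\int af(s)^P\dd P$ is at most $C_ne^{-bM}N$ in absolute value, up to a negligible term. Finally, the expected sum over $Y^{K_1}(s)$ is at most $\Sigma_{M,K}$ when $M,K\ge K_1$. For fixed $M$ and $K$, it is at least $\Sigma_{M,K}$ minus a term that is negligible as $K_1\to\infty$, by $(\mathrm T_{k+1})$ and Proposition \ref{P-bad}(a).
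\end{proof}

As in \eqref{upper}, monotonicity in $K$ gives the upper bound $\int aG_1^P\dd P+o(N)$ for patterns in $Y^K(s)$, for each fixed $K$ and each order.

\subsubsection{Step 8: Identification of the limit}

\begin{proposition}\label{P-S}
Property $(\mathrm S_{k+1})$ holds.
\end{proposition}

\begin{proof}
Let $h$ be a small integer fraction of $\tau$, and let $s\in t_k+h\mathbf N$ with $s<t_{k+1}$. We let $T_h^r$ act on densities by push-forward. Define $J_h(f)$ by
$$
\int_Z\psi J_h(f)\,\dd z=\frac1N\int f^P\sum_{z\in P}\big(\psi(z(h))-\psi(T^r_hz)\big)\,\dd P\,.
$$
The integral is over the two-body virtual clusters on $[s,s+h]$, and $z(h)$ is the state of $z$ at time $s+h$ in the isolated evolution of $P$.

The bodies of $Y^K$ evolve in isolation on $I_k$. Compare their actual motion on $[s,s+h]$ with free motion corrected by each two-body virtual cluster. The difference comes from clusters of at least three bodies, and from two-body virtual clusters that are not actual clusters. Such a pair is either contained in a cluster of at least three bodies, or has exactly one body in some cluster of at least two. By Lemma \ref{L-clus} and \eqref{tube}, all these contribute at most $Ch^2N+o(N)$, uniformly in $K$. Applying Proposition \ref{P-fact} at times $s$ and $s+h$, we obtain
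\begin{equation}\label{Euler}
\|f(s+h)-T_h^rf(s)-J_h(f(s))\|_{L^1}\le Ch^2+o(1)\,.
\end{equation}

We now show that $g$ also satisfies \eqref{Euler}. Pairs that are within distance $r$ at time $s$ or $s+h$ contribute $O(r)$. Pairs fast enough to meet twice on the torus contribute $O(h^2)$. For the others, parametrize the loss term by the entrance time and incoming data, and the gain term by the exit time and outgoing data. By (H4) and $Nr^2=1$, the measure becomes the flux measure times $\dd\si\,\dd x$.

Since $g(s)$ is invariant under $\varphi$, the integrands are those of $Q(T_\si g(s))$, except that the positions are shifted by $r$ times a function of the scattering data. Translations are continuous in $L^1(\bT^3)$. Dominated convergence therefore gives, in $L^1(Z)$,
$$
J_h(g(s))=\int_0^hT^r_{h-\si}Q(T_\si g(s))\,\dd\si+O(h^2)+o(1)\,.
$$
Approximate $\si\mapsto T_{h-\si}Q(T_\si g(s))$ by step functions and apply the mean ergodic theorem. The integral converges to $\int_0^hT_{h-\si}\langle Q(T_\si g(s))\rangle\dd\si$. By \eqref{Bol}, we have $|g(s+\si)-T_\si g(s)|\le C\si G_1$. Hence \eqref{Euler} holds for $g$.

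Let $d(s)=\limsup_{r\to0}\|f(s)-g(s)\|_{L^1}$. By Lemma \ref{L-clus}, $d(t_k)=0$. Both functions are bounded by $CG_1$, so \eqref{tube} gives
$$
\|J_h(f)-J_h(g)\|_{L^1}\le C(h+r)\int(1+|v|)|f-g|\,\dd z\,.
$$
Cutting the velocities at $R\ge1$, we get
$$
d(s+h)\le(1+CRh)\,d(s)+Che^{-cR^2}+Ch^2\,.
$$
Thus $d(t_{k+1})\le Ce^{CR\tau}(e^{-cR^2}+h)$. Letting $h\to0$ and then $R\to\infty$ shows that $d(t_{k+1})=0$.

By Lemma \ref{L-conn}, the rest of a pattern is attached to any one of its points. So the integral of $|f(t_{k+1})^P-g(t_{k+1})^P|$ over patterns of order $n$ is at most $C_nN\|f(t_{k+1})-g(t_{k+1})\|_{L^1}=o(N)$. Proposition \ref{P-fact} at $s=t_{k+1}$ concludes the proof.
\end{proof}

\subsubsection{Step 9: End of the proof of Theorem \ref{T-main}}

By Propositions \ref{P-T} and \ref{P-S}, $(\mathrm T_k)$ and $(\mathrm S_k)$ hold for all $k\le L$. Singletons are patterns. So $(\mathrm T_L)$, $(\mathrm S_L)$ and \eqref{upper} show that the expectation of $N^{-1}\sum_{z\in X(T)}\psi(z)$ converges to $\int\psi g(T)\,\dd z$, uniformly over $|\psi(z)|\le\|z\|$.

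By $(\mathrm T_L)$ and Proposition \ref{P-loc}, this random variable is arbitrarily close in mean to
$$
F(\om)=\frac1N\sum_{\Delta:\,B_0\subset\om}\tilde\chi(\Delta;\om\setminus B_0)\,\psi(z_\Delta)\,.
$$
The sum is over the histories up to $T$ with $\|B_0\|\le K$, and $z_\Delta$ is the endpoint. By locality, removing $z$ from $\om$ changes $F$ by at most $Cd_z/N$, where $d_z$ counts the connected subsets of $\om$ of bounded order containing $z$. We saw that $\bE\sum d_z^2\le CN$. Thus \eqref{Poinc} gives $\Var F=O(1/N)$, and the theorem follows. \qed

\section{Conclusions and Perspectives}

We first comment on the class of solutions. The theorem is conditional on a Gaussian bound, as are those of \cite{DHM1,DHM2}. The condition can be met for arbitrarily large $T$. Measure a perturbation $h$ of a solution in the norm $\sup_ze^{\beta(t)\|z\|}|h(t,z)|$, with $\beta(t)$ decreasing linearly from $\beta$ to $\beta/2$. Energy conservation gives
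$$
\|h(t)\|\le\|h(0)\|+C\int_0^t(t-s)^{-1/2}\big(\|h(s)\|+\|h(s)\|^2\big)\,\dd s\,.
$$
So the Gaussian bound on $[0,T]$ persists under small perturbations, in particular near the equilibria $Ce^{-\beta\|z\|}$. The lower bound on $g_0$ is used only in Step 5, to compare the initial data with and without a cluster.

The proof gives no rate of convergence. For identical hard spheres, the results of \cite{DHM1,DHM2} are quantitative and do not need our lower bound. What is gained here is that the collision law may be arbitrary within (H1)-(H4).

Finally, the mass ratio and the Knudsen number are fixed while $r\to0$, although they may be as small as one wishes. We do not prove the subsequent limit to the Vlasov-Navier-Stokes system. A mass ratio that vanishes like a power of $r$ is also outside our result. In that regime a single molecule influences an unbounded number of others, and the locality used in Steps 4 and 5 is lost.

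\end{document}
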